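\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\ii}{\mathrm i}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wM}{\widetilde M}
\newcommand{\wA}{\widetilde A}
\newcommand{\vot}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Causal isomorphism of quantum spreadable sequences]{A classification of quantum spreadable sequences up to causal isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

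\begin{abstract}
A quantum spreadable sequence in a tracial W$^*$-probability space is free and identically distributed over its tail algebra $B$, and so is described by an inclusion $B\subset A$. We ask how much of this inclusion is remembered by the one-sided shift. Our main result is that, when $B$ has nontrivial relative commutant, a complete invariant is the inclusion of $B$ in $A*_B(B\vot L(\Z))$. In particular one-sided and two-sided isomorphism coincide, in contrast with classical probability. If $B\subset A$ is a subfactor of finite index, the complete invariant is the tensor category of $B$-bimodules generated by $L^2(A)$. In the hyperfinite finite depth case, the isomorphism classes correspond to the nontrivial unitary fusion categories.
\end{abstract}

\maketitle

\section*{Introduction}

A basic problem about a stationary sequence $(\xi_0,\xi_1,\dotsc)$ of random variables is to decide when it can be recoded as another one, reversibly and in a way which commutes with the shift. For spreadable sequences the first step is the theorem of Ryll-Nardzewski \cite{rn}, which reduces the problem to mixtures of i.i.d.\ sequences. What happens next depends on which codes are allowed. If the sequences are extended to $\Z$ and the code may read in both directions, then i.i.d.\ sequences are classified by entropy, by Ornstein's theorem \cite{orn}. One may instead require the code and its inverse to be \textit{causal}, meaning that the $n$th output depends only on inputs of index at least $n$. Then nothing is forgotten: the weights of a finite marginal distribution can be read off from the conditional law of the sequence given its shift.

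In free probability the first step was taken by K\"ostler and Speicher \cite{ksp} for quantum exchangeable sequences, and by Curran \cite{cur} for quantum spreadable ones. Curran's theorem says that an infinite quantum spreadable sequence is free and identically distributed over its tail algebra $B$. The sequence therefore generates an amalgamated free product $M=A*_BA*_B\dotsb$, where $A$ is generated by $B$ and the first term, and $M$ carries a shift endomorphism $\sigma$. Entropy is of no help with the second step, as it vanishes for the free shift \cite{sto}. Hiai and Ueda \cite{hu} observed that, already for two-sided shifts with $B=\C$, the classification is tied to the isomorphism problem for the free group factors. That problem has recently been solved by OpenAI \cite{oai}.

In this paper we carry out the second step for causal codes and for general tail algebras. Two sequences are \textit{causally isomorphic} if there is a trace-preserving isomorphism between the algebras they generate which intertwines the one-sided shifts. We say that the tail algebra has \textit{nontrivial relative commutant} if
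\begin{equation}\tag{R}
 z(B'\cap M)\neq zZ(B)\qquad\text{for every nonzero projection } z\in Z(B).
\end{equation}
For a factor $B$ this just means that $B'\cap M\ne\C$. It holds for non-constant sequences with trivial tail, for proper subfactors $B\subset A$ of finite index, and for crossed products $A=B\rtimes G$ by nontrivial groups. Our main result is as follows (see Sections \ref{background} and \ref{causal} for definitions).

\begin{maintheorem}\label{mainthm}
Consider two infinite quantum spreadable sequences in tracial W$^*$-probability spaces with separable preduals. Let $B_1\subset A_1$ and $B_2\subset A_2$ be the associated inclusions, and assume that both satisfy \textup{(R)}. The following conditions are equivalent:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The sequences are causally isomorphic.
\item Their two-sided shifts are conjugate.
\item There is a trace-preserving isomorphism
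\[
 A_1*_{B_1}(B_1\vot L(\Z))\longrightarrow A_2*_{B_2}(B_2\vot L(\Z))
\]
which carries $B_1$ onto $B_2$.
\end{enumerate}
\end{maintheorem}

Condition (iii) involves no dynamics, and in important cases it can be decided completely. For a subfactor $B\subset A$ of finite index, let $\mc C(B\subset A)$ be the tensor category of $B$-bimodules generated by $L^2(A)$.

\begin{maintheorem}\label{secondthm}
For quantum spreadable sequences as above, the following hold.
\begin{enumerate}
\item If $B=\C$ and $A\neq\C$ is hyperfinite, the sequence is causally isomorphic to a sequence of free semicircular variables.
\item If $B_k\subsetneq A_k$, $k=1,2$, are inclusions of $\mathrm{II}_1$ factors of finite index, the sequences are causally isomorphic if and only if some isomorphism $B_1\to B_2$ carries $\mc C(B_1\subset A_1)$ onto $\mc C(B_2\subset A_2)$.
\item Among sequences for which $B\subsetneq A$ is a hyperfinite subfactor of finite index and finite depth, the causal isomorphism classes are in bijection with the nontrivial unitary fusion categories, up to unitary equivalence.
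\end{enumerate}
\end{maintheorem}

For example, by (1) a free sequence of projections of any trace in $(0,1)$ can be causally recoded as a free semicircular sequence. By (2), the shift does not remember the index of the tail algebra, since $A$ may be replaced by the basic construction $\langle A,e_B\rangle$. But if $A=B\rtimes G$ for an outer action of a finite group, it does remember $G$.

Both theorems rest on an absorption result, Theorem \ref{absorb}: up to causal isomorphism, one may freely adjoin to $A$ a semicircular family commuting with $B$. Condition (R) is necessary and sufficient for this. We do not classify the sequences for which (R) fails.

Taking $A=L(\Z)$ and passing to crossed products, the absorption theorem gives $L(\F_2)\cong L(\F_\infty)$. We do not use the theorem of \cite{oai}, but we owe our strategy to that paper and to Shlyakhtenko \cite{shl2}, who has developed it further for semicircular algebras in \cite{shl3}. The strategy is to use trace-preserving flows which hardly move the generators but move a long word substantially, and then to pass to a limit. In \cite{oai} the vector field is found by approximately solving a linear equation, so that the word moves in a prescribed way. Our fields must be stationary and causal, and we solve no such equation. We allow an error as large as the intended motion, and show that it disappears when many short flows are composed at increasingly fine scales (Proposition \ref{zeno}). An iteration by partial gains also appears in \cite{shl2}. We know of no earlier result on the causal problem, or on the classification over a nontrivial tail algebra.

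Section \ref{background} fixes notation and recalls Curran's theorem. In Section \ref{causal} we prove the implications (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii), and reduce absorption to the existence of certain flows. Section \ref{flows} gives a general construction of causal flows. In Section \ref{hard} we choose suitable ones and complete the proof of Theorem \ref{mainthm}. Section \ref{finite} treats tail algebras of finite index.

\section{Background and notations}\label{background}

\begin{para}\textbf{Notations.}
We let $\N=\{0,1,2,\dotsc\}$. All von Neumann algebras have separable predual and come with a faithful normal tracial state $\tau$, and $|x|_2=\tau(x^*x)^{1/2}$. Embeddings and isomorphisms are unital, normal and trace-preserving. They are \textit{over $B$} if they fix $B$ pointwise. The trace-preserving conditional expectation onto a subalgebra $N$ is $E_N$, and $E=E_B$. We call $x$ \textit{centered} if $E(x)=0$. Note that if $X$ commutes with $B$, then $E(X)\in Z(B)$ and $E(Xx)=E(xX)$ for all $x$.
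\end{para}

\begin{para}\textbf{Freeness with amalgamation.}
Let $(N_\alpha)$ be a family of algebras containing $B$. A \textit{reduced word} of \textit{type} $(\alpha_1,\dotsc,\alpha_n)$ is a product $x_1\dotsb x_n$ of centered elements $x_j\in N_{\alpha_j}$, where $\alpha_j\neq\alpha_{j+1}$. The family is \textit{free over $B$} if reduced words are centered. In that case $E(x^*y)=0$ for reduced words of different types, where elements of $B$ count as words of the empty type. Freeness is preserved when members of the family are grouped together. We will often use that
\begin{equation}\label{single}
 E(xwy)=0
\end{equation}
if $w$ is centered and lies in an algebra which is free over $B$ from one containing $x$ and $y$.
\end{para}

\begin{para}\textbf{Semicircular elements.}
Let $s$ be a standard semicircular element, and consider $P*_B(B\vot W^*(s))$. The moment-cumulant formula \cite{sp} gives
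\begin{equation}\label{cov}
 E_P(sxs)=E(x)\qquad(x\in P),
\end{equation}
and, for any monomial $y$ in $s$ and elements of $P$,
\begin{equation}\label{sd}
 \tau(sy)=\sum_{y=y'sy''}\tau\bigl(E(y')E(y'')\bigr).
\end{equation}
Let $U_0=1,U_1=s,\dotsc$ be the orthonormal Chebyshev polynomials in $s$. A derivation which sends $s$ to $\xi$ sends $U_k$ to $\sum_{a+c=k-1}U_a\xi U_c$.
\end{para}

\begin{para}\textbf{Quantum spreadable sequences.}
Let $(\rho_i)_{i\in\N}$ be unital $*$-homomorphisms from a unital $*$-algebra $C$ into $(M,\tau)$, whose ranges generate $M$. Following \cite{cur}, the sequence is \textit{quantum spreadable} if
\[
 \sum_{i_1,\dotsc,i_m}\tau\bigl(\rho_{i_1}(c_1)\dotsb\rho_{i_m}(c_m)\bigr)u_{i_1j_1}\dotsb u_{i_mj_m}=\tau\bigl(\rho_{j_1}(c_1)\dotsb\rho_{j_m}(c_m)\bigr)1
\]
for all choices of $c_1,\dotsc,c_m$ and $j_1,\dotsc,j_m$, and for every \textit{quantum increasing sequence} $(u_{ij})$. The latter is a finite matrix of projections whose columns sum to $1$, with $u_{ij}u_{i'j'}=0$ for $j<j'$ and $i\geq i'$. We use this notion only through the following result.
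\end{para}

\begin{theorem}[\cite{cur}]
The sequence $(\rho_i)$ is quantum spreadable if and only if it is free and identically distributed with respect to the expectation onto the tail algebra $B=\bigcap_nW^*(\rho_i(C):i\geq n)$.
\end{theorem}

Thus, with $A=W^*(B,\rho_0(C))$, the algebra $M$ is the free product over $B$ of copies $A^{(i)}$, $i\in\N$, of $A$. Every inclusion $B\subset A$ occurs, with $C=A$. We call $i$ a \textit{site} and write $a^{(i)}$ for the copy of $a$ at that site. For $I\subset\N$, elements of $M_I=W^*(B,A^{(i)}:i\in I)$ are said to be \textit{supported} on $I$. Each injective map $\N\to\N$ induces an embedding of $M$ into itself over $B$. The \textit{shift} $\sigma$ is induced by $i\mapsto i+1$, and the \textit{two-sided shift} is defined in the same way with $\Z$ in place of $\N$.

\section{Causal isomorphisms}\label{causal}

\begin{definition}
A \textit{causal isomorphism} between two sequences is an isomorphism $\pi:M_1\to M_2$ of the algebras they generate such that $\pi\sigma=\sigma\pi$.
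\end{definition}

Such a map carries $\sigma^n(M_1)$, which is generated by the terms of index at least $n$, onto $\sigma^n(M_2)$. In particular it carries $B_1$ onto $B_2$.

\begin{remark}
Condition (R) clearly holds if $B=\C\neq A$. More generally, it holds if $B$ is central in $A$ and $zA\neq zB$ for all nonzero projections $z\in B$. If $A=B\rtimes G$ and $g\neq e$, then $u_g^{(0)}u_g^{(1)*}$ is a centered unitary commuting with $B$, so again (R) holds. It fails if $A=B*Q$ with $B$ diffuse.
\end{remark}

The first two implications of Theorem \ref{mainthm} do not require (R).

\begin{proof}[Proof of \textup{(i)} $\Rightarrow$ \textup{(ii)} $\Rightarrow$ \textup{(iii)}]
The two-sided system is the inductive limit of $M\xrightarrow{\sigma}M\xrightarrow{\sigma}\dotsb$, so (i) implies (ii). The translates of a reduced word tend weakly to $0$, so the fixed point algebra of the two-sided shift is $B$. Let $t$ be the generator of $L(\Z)$ in $A*_B(B\vot L(\Z))$. The algebras $t^iAt^{-i}$, $i\in\Z$, are free over $B$. Using the automorphisms $t\mapsto\lambda t$, $|\lambda|=1$, we see that $\tau(xt^k)=0$ for $k\ne0$ and $x$ in the algebra they generate. So $A*_B(B\vot L(\Z))$ is the crossed product by the two-sided shift, and (ii) implies (iii).
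\end{proof}

For the remaining implication, put
\[
 \Lambda=B\vot L(\F_\infty),\qquad \wA=A*_B\Lambda,
\]
and let $\wM\supset M$ be the free product over $B$ of copies $\wA^{(i)}$, $i\in\N$. Its shift is again denoted $\sigma$. Choose free standard semicircular generators $s_1,s_2,\dotsc$ of $L(\F_\infty)$. Then $\wM$ is generated by the algebras
\begin{equation}\label{family}
 A^{(i)},\qquad B\vot W^*(s_p^{(i)})\qquad(i\geq0,\ p\geq1),
\end{equation}
which are free over $B$. We identify $s_p$ with $s_p^{(0)}$.

\begin{theorem}\label{absorb}
Condition \textup{(R)} holds if and only if there is a causal isomorphism $M\to\wM$ over $B$.
\end{theorem}

The ``if'' part is clear, since $zs_1$ commutes with $B$ and does not lie in $B$. We now reduce the ``only if'' part to a statement about flows. Let $\mc G$ be the group of automorphisms of $\wM$ over $B$ which commute with $\sigma$, and put $\Delta(y)=|y-E_M(y)|_2$. We say that $\theta\in\mc G$ \textit{moves $F$ by less than $\epsilon$} if $|\theta(x)-x|_2<\epsilon$ for all $x\in F$. These displacements are subadditive under composition, and are unchanged by inversion.

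The first step is an equivariant form of the limiting arguments in \cite{shl2,oai,shl3}.

\begin{proposition}\label{limit}
Let $(h_n)$ be a countable family in $\wM$ such that $M$ and the elements $\sigma^i(h_n)$ generate $\wM$. Suppose that for every $n$, every finite $F\subset M$ and every $\epsilon>0$, there is $\theta\in\mc G$ which fixes $h_k$ for $k\neq n$, moves $F$ by less than $\epsilon$, and satisfies $\Delta(\theta(h_n))<\epsilon$. Then there is a causal isomorphism $M\to\wM$ over $B$.
\end{proposition}

\begin{proof}
Given $n$, $F$ and $\epsilon$, apply the hypothesis to $h_1,\dotsc,h_n$ in turn with tolerance $\epsilon/n$. After choosing $\theta_k$, add $E_M(\theta_k(h_k))$ to $F$. The product $\theta_n\dotsb\theta_1$ moves the original set $F$ by less than $\epsilon$, and sends each $h_k$, $k\leq n$, to within $\epsilon$ of $M$. So there is a sequence $\psi_n\in\mc G$ which converges pointwise to the identity on $M$, with $\Delta(\psi_n(h_k))\to0$ for all $k$. We have
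\[
 \Delta(xy)\leq\|x\|\Delta(y)+\|y\|\Delta(x),\qquad\Delta(\sigma(y))\leq\Delta(y).
\]
Hence the set of $y\in\wM$ with $\Delta(\psi_n(y))\to0$ is a $\sigma$-invariant, $|\;|_2$-closed $*$-subalgebra. It contains $M$ and the $h_k$, so it is $\wM$.

Let $(x_k)$ and $(y_k)$ be $|\;|_2$-dense sequences in $M$ and $\wM$. We construct $\pi_n\in\mc G$ and finite sets $F_n\subset M$, starting with $\pi_0=\mathrm{id}$ and $F_0=\emptyset$. By the first paragraph there is $\psi\in\mc G$ which moves $F_{n-1}$ by less than $2^{-n}$ and satisfies $\Delta(\psi\pi_{n-1}^{-1}(y_k))<2^{-n}$ for $k\leq n$. Put $\pi_n=\pi_{n-1}\psi^{-1}$. Form $F_n$ by adding to $F_{n-1}$ the elements $x_n$ and $x_{k,n}=E_M(\pi_n^{-1}(y_k))$, $k\leq n$.

Then $|\pi_n(x)-\pi_{n-1}(x)|_2<2^{-n}$ for $x\in F_{n-1}$. So $\pi_n|_M$ converges pointwise to an embedding $\pi:M\to\wM$ over $B$ which intertwines the shifts. Moreover $|\pi(x_{k,n})-y_k|_2\leq2\cdot2^{-n}$. The range of $\pi$ is thus a $|\;|_2$-dense von Neumann subalgebra, and $\pi$ is onto.
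\end{proof}

The next result is the mechanism which produces such automorphisms $\theta$. A flow of short duration $t$ will rotate $h$ by an angle $t$ towards a new direction in $M$, with an error of order $t^2$. The error therefore has squared norm of order $t^4$, which is negligible even after $t^{-2}$ steps.

\begin{proposition}\label{zeno}
Let $0\neq h\in\wM$. For each $m$, let $(\theta_{m,t})_{t\in\mathbb R}$ be a one-parameter subgroup of $\mc G$ with skew-adjoint generator $\delta_m$ on $L^2(\wM)$. Suppose that, as $m\to\infty$:
\begin{enumerate}
\item $|\theta_{m,t}(x)-x|_2\to0$ for all $x\in M$ and $t\in\mathbb R$;
\item $|\delta_m(x)|_2$ is bounded for each $x$ in a dense subspace $\mc D$ of $L^2(\wM)$;
\item $h$ is in the domain of $\delta_m^2$, and $\xi_m=\delta_m(h)$ lies in $L^2(M)$;
\item $\xi_m\to0$ and $\delta_m(\xi_m)\to-h$ weakly.
\end{enumerate}
Then for every finite $F\subset M$ and $\epsilon>0$, some finite product $\theta$ of the $\theta_{m,t}$ moves $F$ by less than $\epsilon$ and satisfies $\Delta(\theta(h))<\epsilon$.
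\end{proposition}

\begin{proof}
Assume that $|h|_2=1$. By (4), $K=\sup_m|\delta_m(\xi_m)|_2$ is finite, and $|\xi_m|_2^2=-\langle\delta_m(\xi_m),h\rangle\to1$. Write $\delta_m=\ii D_m$, and let $\mu_m$ be the spectral measure of $D_m$ at $h$. Its fourth moment is at most $K^2$. Fix a free ultrafilter $\omega$ and let $\mu$ be the weak limit of $\mu_m$ along $\omega$. The fourth moment of $\mu$ is also finite.

For a continuous function $f$ of at most linear growth, let $Jf$ be the weak limit of $f(D_m)h$ along $\omega$. Since $|f|^2$ is uniformly integrable, $|Jf|_2\leq\|f\|_{L^2(\mu)}$. So $J$ extends to a contraction $L^2(\mu)\to L^2(\wM)$. Writing $\lambda$ for the identity function, we have $J1=h$ and $J\lambda=0$.

We claim that $J\lambda^2=h$. Let $\phi_R$ be the truncation of $\lambda$ to $[-R,R]$, so that $|\lambda-\phi_R|\leq\lambda^2/R$. For $x\in\mc D$,
\[
 |\langle D_m^2h-D_m\phi_R(D_m)h,x\rangle|\leq KR^{-1}|\delta_m(x)|_2.
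\]
Now $D_m^2h\to h$ weakly, and $\lambda\phi_R\to\lambda^2$ in $L^2(\mu)$. Letting $m\to\omega$ and then $R\to\infty$ proves the claim.

By dominated convergence, as $t\to0$ we have in $L^2(\mu)$
\[
 e^{-\ii t\lambda}=1-\ii t\lambda-\tfrac12t^2\lambda^2+o(t^2),\qquad \ii\lambda e^{-\ii t\lambda}=\ii\lambda+t\lambda^2+o(t).
\]
Fix $\eta>0$. Applying $J$, we find for all sufficiently small $t>0$ that, weakly along $\omega$,
\[
 \theta_{m,-t}(h)\to(1-\tfrac12t^2)h+r_1,\qquad\theta_{m,-t}(\xi_m)\to th+r_2,
\]
where $|r_1|_2\leq\eta t^2$ and $|r_2|_2\leq\eta t$.

For $y\in\wM$ with $|y|_2=1$, put $c(y)=|\langle y,h\rangle|$ and $q(y)=|E_M(y)|_2^2$. The vectors $E_M(y)$ and $\xi_m$ lie in $L^2(M)$ and are asymptotically orthogonal. By (1), $\langle\theta_{m,t}(y),E_M(y)\rangle\to q(y)$, and we have just seen that $\lim_\omega|\langle\theta_{m,t}(y),\xi_m\rangle|\geq t(c(y)-\eta)$. By Bessel's inequality we can therefore choose $m$ so that $y'=\theta_{m,t}(y)$ satisfies
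\[
 q(y')\geq q(y)+t^2c(y)^2-3\eta t^2,\qquad |c(y')-(1-\tfrac12t^2)c(y)|\leq2\eta t^2,
\]
and so that $\theta_{m,t}$ moves $F$ as little as we like. The second inequality gives $c(y')^2\geq(1-t^2)c(y)^2-4\eta t^2$. Hence $q+c^2$ decreases by at most $7\eta t^2$ in this step.

Start from $y=h$ and take $n$ such steps, where $nt^2=L$ and each step moves $F$ by less than $\epsilon/n$. The resulting element $y$ satisfies $q(y)+c(y)^2\geq1-7\eta L$ and $c(y)\leq e^{-L/2}+4\eta$. Therefore
\[
 \Delta(y)^2=1-q(y)\leq7\eta L+(e^{-L/2}+4\eta)^2.
\]
It remains to choose $L$ large, then $\eta$ small, and then $n$ large.
\end{proof}

\section{Causal flows}\label{flows}

In this section we construct flows which, at each site $i$, rotate $A^{(i)}$ by an inner derivation and translate $s_p^{(i)}$. The coefficients are supported on $[i,\infty)$. The trace identity below is a version of the adjoint formula for Voiculescu's liberation derivation \cite{voi1}, and the exponentiation follows the idea of \cite{voi2}.

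Let $\mc P$ be the $*$-algebra of \textit{polynomials}, generated by the $A^{(i)}$ and the $s_p^{(i)}$. Reduced words are taken with respect to the family \eqref{family} unless stated otherwise. Let $\ell_i$ be the orthogonal projection onto the closed span of the reduced words which begin in $A^{(i)}$. Put $\ell=\ell_0$, and let $r$ be the corresponding projection for words which end in $A^{(0)}$. These projections are $B$-bimodular, and $\ell(y^*)=r(y)^*$.

\begin{definition}
A \textit{letter} is an element of the unit ball of some $A^{(i)}$, or one of the elements $s_p^{(i)}/2$. For $R\geq1$ and $y\in\wM$, let $N_R(y)$ be the infimum of $\sum_k|c_k|R^{n_k}$ over all expansions $y=\sum_kc_ky_k$, where $c_k\in\C$ and $y_k$ is a product of $n_k$ letters. We call $y$ \textit{analytic} if $N_2(y)<\infty$.
\end{definition}

The function $N_R$ is countably subadditive and submultiplicative, and dominates the operator norm. The analytic elements form a $*$-algebra which contains $\mc P$. Relabelling the sites does not increase $N_R$.

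\begin{proposition}\label{flow}
Fix $p$ and put $s=s_p$. Let $X_k,Y_k\in B'\cap M$, $1\leq k\leq m$, be such that $X_k$, $Y_k$, $\ell(X_k)$ and $r(Y_k)$ are analytic. Put
\[
 \Xi=\sum_k(X_ksY_k-Y_k^*sX_k^*),\qquad \xi^0=\sum_k\bigl(Y_k\ell(X_k)-r(Y_k)X_k\bigr),\qquad\xi=\xi^0+\xi^{0*}.
\]
There is a one-parameter subgroup of $\mc G$ whose generator $\delta$ satisfies
\begin{equation}\label{field}
 \delta(a^{(i)})=[\sigma^i(\Xi),a^{(i)}],\qquad\delta(s^{(i)})=\sigma^i(\xi),\qquad\delta(s_q^{(i)})=0\quad(q\neq p).
\end{equation}
Analytic elements lie in the domain of every power of $\delta$, and $\delta$ acts on their expansions term by term, as a $*$-derivation.
\end{proposition}

\begin{proof}
Let $\mc F$ be the algebraic free product over $B$ of the algebras $A^{(i)}$ and $B\otimes\C[s_q^{(i)}]$. It maps onto $\mc P$. The elements $\Xi=-\Xi^*$ and $\xi=\xi^*$ commute with $B$, so \eqref{field} defines a $*$-derivation $\delta:\mc F\to\wM$ vanishing on $B$. We have $\delta=\sum_i\delta^{(i)}$, where $\delta^{(i)}$ acts only on $A^{(i)}$ and $s^{(i)}$. We first show that $\tau\circ\delta^{(0)}=0$. The proof for the other sites is the same.

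Let $\mc F_0\subset\mc F$ be the subalgebra which does not involve $s=s^{(0)}$. We claim that
\begin{equation}\label{adjoint}
 \tau(\delta^{(0)}(x)s)=-\tau(x\xi)\qquad(x\in\mc F_0).
\end{equation}
We may assume that $x=x_1\dotsb x_n$ is a reduced word, possibly of the empty type. Write $x_{\leq j}=x_1\dotsb x_j$ and $x_{>j}=x_{j+1}\dotsb x_n$. Then
\[
 \delta^{(0)}(x)=\sum_{j=0}^n\varepsilon_j\,x_{\leq j}\,\Xi\,x_{>j},\qquad\varepsilon_j=\chi_{j+1}-\chi_j,
\]
where $\chi_j=1$ if $1\le j\le n$ and $x_j$ is taken from $A^{(0)}$, and $\chi_j=0$ otherwise. If $X,Y\in B'\cap M$, then by \eqref{cov},
\[
 \tau(x_{\leq j}XsYx_{>j}s)=\tau\bigl(E(Xx_{\leq j})E(x_{>j}Y)\bigr).
\]
So \eqref{adjoint} follows by applying the identity
\begin{equation}\label{bilinear}
 \sum_j\varepsilon_j\,\tau\bigl(E(Xx_{\leq j})E(x_{>j}Y)\bigr)=-\tau\bigl(x\,(Y\ell(X)-r(Y)X)\bigr)
\end{equation}
to the pairs $(X_k,Y_k)$ and $(-Y_k^*,X_k^*)$.

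We prove \eqref{bilinear} for all $X,Y\in M$. Both sides are bilinear and $|\;|_2$-continuous, so we may take $X$ and $Y$ to be reduced words, possibly of the empty type. Then $Y\ell(X)-r(Y)X$ is either $0$, or is $\pm YX$ with $YX$ reduced and of nonempty type. The $j$th term on the left vanishes unless $x_{\leq j}$ has the type of $X^*$ and $x_{>j}$ has the type of $Y^*$. If there is no such $j$, both sides are $0$. If there is one, that term equals $\varepsilon_j\tau(xYX)$, while $Y\ell(X)-r(Y)X=-\varepsilon_jYX$. This proves \eqref{bilinear}, and hence \eqref{adjoint}. Taking $x\in B$ shows in particular that $\xi$ is centered.

The functional $\tau\circ\delta^{(0)}$ vanishes on commutators. Modulo commutators, $\mc F$ is spanned by $\mc F_0$, the elements $bU_k$ with $b\in B$, and the words
\[
 x_1U_{k_1}\dotsb x_nU_{k_n},\qquad n\geq1,\quad k_j\geq1,\quad x_j\in\mc F_0\text{ centered}.
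\]
Write $\wM=P*_B(B\vot W^*(s))$, where $P$ is generated by $\mc F_0$, and consider reduced words for these two free factors. For $x\in\mc F_0$, the element $\delta^{(0)}(x)$ lies in the span of $PsP$. It is thus a sum of reduced words with exactly one entry from $B\vot W^*(s)$, and has trace $0$. Similarly $\delta^{(0)}(U_k)=\sum U_a\xi U_c$ is a sum of reduced words with exactly one entry from $P$, so $\tau(\delta^{(0)}(bU_k))=0$.

For a word of the third kind, use the Leibniz rule and rotate each term cyclically. Then $\delta^{(0)}(x_j)$ is paired with a reduced word having $n$ entries from $B\vot W^*(s)$, and $\delta^{(0)}(U_{k_j})$ is paired with a reduced word having $n$ entries from $P$. All terms therefore vanish if $n\geq2$. If $n=1$, both terms vanish unless $k_1=1$, and then they cancel by \eqref{adjoint}.

We conclude that $\tau\circ\delta=0$, so that $\tau(\delta(x)y)=-\tau(x\delta(y))$ on $\mc F$. Hence $\delta$ descends to a skew-symmetric operator on $\mc P\subset L^2(\wM)$, which commutes with $\sigma$. Denote its closure again by $\delta$.

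There is a constant $C$ such that $N_2(\delta(y))\leq C$ for every letter $y$. Let $1\leq R'<R\leq2$. For a product $y$ of $n$ letters we have
\[
 N_{R'}(\delta(y))\leq Cn(R')^{n-1}\leq CR^n/(R-R').
\]
So if $N_R(y)<\infty$, then $y$ is in the domain of $\delta$, its expansion may be differentiated term by term, and $N_{R'}(\delta(y))\leq CN_R(y)/(R-R')$. The Leibniz rule holds for such elements. Decreasing $R$ from $2$ to $1$ in $k$ equal steps gives
\[
 \|\delta^k(y)\|\leq(Ck)^kN_2(y).
\]
Thus polynomials are analytic vectors, and $\delta$ is skew-adjoint by Nelson's theorem \cite{nel}.

For $|t|<(eC)^{-1}$ and $y\in\mc P$, the series $e^{t\delta}y=\sum_kt^k\delta^k(y)/k!$ converges in operator norm. By the Leibniz rule it defines a $*$-homomorphism $\mc P\to\wM$, which fixes $B$ and commutes with $\sigma$. This homomorphism is implemented by the unitary $e^{t\delta}$, which fixes the trace vector. The same holds for $-t$, so it extends to an element of $\mc G$. The group law gives the result for all $t$.
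\end{proof}

\section{A nontrivial relative commutant implies absorption}\label{hard}

Throughout this section we assume (R). We first produce a centered analytic unitary which commutes with $B$. The proof of the first lemma is a standard argument from Popa's intertwining technique \cite{pop2}.

\begin{lemma}\label{central}
Let $z_0\in Z(B)$ be a nonzero projection. There is a nonzero centered self-adjoint $y\in z_0(B'\cap M)$ which is a polynomial in $A^{(0)}$ and $A^{(1)}$, and which changes sign when these two sites are exchanged.
\end{lemma}

\begin{proof}
Put $H=L^2(A)\ominus L^2(B)$. By (R), $z_0(B'\cap M)$ contains a nonzero centered element. Applying a suitable $\ell_i$, we obtain a nonzero $B$-central vector $\eta\in z_0H\otimes_BK$, for some $B$-bimodule $K$. The normal positive functional $T\mapsto\langle(T\otimes1)\eta,\eta\rangle$ on the basic construction $\langle A,e_B\rangle$ is invariant under conjugation by unitaries of $B$. Its density with respect to the canonical semifinite trace therefore commutes with $B$. A spectral projection of the density gives a nonzero sub-bimodule of $z_0H$ of finite right dimension.

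After cutting on the right by a central projection of $B$, this sub-bimodule is isomorphic, as a right module, to $q(\C^n\otimes L^2(B))$ for a projection $q\in M_n(B)$. So there are a $*$-homomorphism $\psi:B\to qM_n(B)q$ and a nonzero row $\zeta$ with entries in $z_0H$, such that $b\zeta=\zeta\psi(b)$ for $b\in B$. Then $\zeta\zeta^*\in L^1(A)$ commutes with $B$. Let $f$ be its spectral projection for $[0,R]$. For large $R$, the row $a=f\zeta-E(f\zeta)$ is nonzero. Its entries $a_j\in z_0A$ are centered, and $ba=a\psi(b)$.

It follows that $y_0=\sum_ja_j^{(0)}a_j^{(1)*}$ commutes with $B$. By freeness,
\begin{equation}\label{nonzero}
 |y_0|_2^2=\sum_{j,k}|E(a_j^*a_k)|_2^2>0.
\end{equation}
Exchanging the two sites sends $y_0$ to $y_0^*$, which is orthogonal to $y_0$. Take $y=\ii(y_0-y_0^*)$.
\end{proof}

\begin{lemma}\label{unitary}
Let $z_0\in Z(B)$ be a nonzero projection. There are a nonzero projection $z\leq z_0$ in $Z(B)$, an integer $d$ and a centered unitary $v$ of the algebra $z(B'\cap M_{[0,d)})$ such that:
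\begin{enumerate}
\item $v$ and $\ell(v)$ have expansions in letters from $A^{(0)},\dotsc,A^{(d-1)}$ with $\sum_k|c_k|2^{n_k}<\infty$;
\item $E(\ell(v)v^*)\geq z/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y$ from Lemma \ref{central}. After multiplying it by a positive element of $Z(B)$, we may assume that $E(y^2)=z$ is a nonzero projection and that $y=zy$. Put $x_n=n^{-1/2}\sum_{k<n}\sigma^{2k}(y)$. The summands are free over $B$ and commute with $B$. So the moment-cumulant formula gives $E(x_n^j)\to\tau(s^j)z$ in norm for each $j\geq1$, where $s$ is standard semicircular. The odd moments $E(x_n^j)$ vanish, because a permutation of the sites changes the sign of $x_n$.

We have $\tau(\cos2s)=J_1(4)/2<0$, where $J_1$ is the Bessel function. The cosine is bounded above by its Taylor polynomials of degree divisible by $4$, and these converge to it uniformly on compact sets. Hence $zE(\cos2x_n)\leq0$ for some $n$. Put $x=x_n$ and $d=2n$.

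Identify $zZ(B)$ with $L^\infty(\Omega)$. For almost every $\omega\in\Omega$, the function $t\mapsto\sum_j(\ii t)^jE(x^j)(\omega)/j!$ is real and continuous, equals $1$ at $t=0$, and is at most $0$ at $t=2$. Its first positive zero $\gamma(\omega)$ is measurable, and defines an element $\gamma\in zZ(B)$. Then $v=z\exp(\ii\gamma x)$ is a centered unitary of $z(B'\cap M_{[0,d)})$.

Since $\gamma x$ is a polynomial, $v$ has an expansion with $\sum_k|c_k|R^{n_k}<\infty$ for every $R$. By induction on $n$, a product of $n$ letters from the $A^{(i)}$ is a sum of at most $2^n$ reduced words, possibly of the empty type. Each of these has at most $n$ entries, whose norms have product at most $2^n$. So applying $\ell_i$ to such a product gives an expansion with $\sum_k|c_k|2^{n_k}\leq8^n$. This proves (1), for every $\ell_i(v)$.

Finally $v=\sum_{i<d}\ell_i(v)$. The central elements $E(\ell_i(v)v^*)=E(\ell_i(v)\ell_i(v)^*)$ are positive and sum to $z$. After shrinking $z$, one of them is at least $z/d$. After permuting the sites, it is the one with $i=0$.
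\end{proof}

\begin{para}\label{construction}\textbf{The flows.}
Fix $z$, $d$ and $v$ as in Lemma \ref{unitary}. Fix also $p$, and put $s=s_p$. Let $m\geq2d$. In what follows, constants in $O(\cdot)$ do not depend on $m$.

For $1\leq n\leq m+1$, let $w_n$ be the image of $v$ under the relabelling $i\mapsto m(nd+i)$ of the sites. It is supported on
\[
 I_n=\{m(nd+i):0\leq i<d\}.
\]
The sets $I_n+[0,d)$ are disjoint from each other and from $[0,m)$. Define unitaries of $z(B'\cap M)$ by
\[
 Y_k=w_1vw_2v\dotsb vw_k,\qquad W=Y_{m+1},\qquad X_k=Y_k^*W=vw_{k+1}\dotsb vw_{m+1}.
\]
Put $g=\ell(v)v^*$, and let $\kappa$ be the inverse of $\sqrt2\,E(g)$ in $zZ(B)$. Consecutive factors of these words are centered and have disjoint supports. Hence $r(Y_k)=0$ and $\ell(X_k)=gX_k$ for $1\leq k\leq m$. Apply Proposition \ref{flow} to the pairs $(\kappa X_k/m,Y_k)$. We obtain a flow $(\theta_{m,t})$, with generator $\delta=\delta_m$, for which
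\[
 \Xi=\frac\kappa m\sum_{k=1}^m(X_ksY_k-Y_k^*sX_k^*),\qquad\xi=\frac\kappa m\sum_{k=1}^m\bigl(Y_kgX_k+(Y_kgX_k)^*\bigr).
\]

We record two facts. By \eqref{cov}, for $x,y,x',y'\in M$,
\begin{equation}\label{orth}
 xs^{(j)}y\perp x's^{(j')}y'\qquad\text{if } j\neq j'\text{ or }E(x'^*x)=0.
\end{equation}
Also, $Y_k^*Y_l$ is $z$ or a product of factors $v^{\pm1}$ and $w_n^{\pm1}$, where exponent $-1$ denotes the adjoint. In this product $w_n^{\pm1}$ occurs exactly once for each $n$ in the interval
\[
 \mc I(k,l)=(\min\{k,l\},\max\{k,l\}],
\]
and does not occur for other $n$.
\end{para}

\begin{lemma}\label{first}
We have $\|\xi\|=O(1)$, $|\Xi|_2=O(m^{-1/2})$ and $|\xi-(W+W^*)/\sqrt2|_2=O(m^{-1/2})$.
\end{lemma}

\begin{proof}
The first estimate is clear. For $k\neq l$ we have $E(X_l^*X_k)=E(X_kX_l^*)=E(Y_k^*Y_l)=0$ by \eqref{single}. So the elements $X_ksY_k$ are orthogonal, which gives the second estimate.

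Put $g_0=g-E(g)$. Then
\[
 \frac\kappa m\sum_kY_kgX_k=\frac W{\sqrt2}+\frac\kappa m\Bigl(\sum_kY_kg_0Y_k^*\Bigr)W.
\]
For $l<k$ put $u=w_{l+1}v\dotsb vw_k$. Then
\[
 \langle Y_kg_0Y_k^*,Y_lg_0Y_l^*\rangle=\tau\bigl((v^*g_0^*v)\,u\,g_0\,u^*\bigr).
\]
Since $v$ commutes with $B$, the element $v^*g_0^*v$ is centered. So the right side is the trace of a reduced word for the free family $M_{[0,d)},M_{I_1},\dotsc,M_{I_{m+1}}$, and vanishes. This gives the third estimate.
\end{proof}

The next lemma is the main estimate. The element $\delta(\xi)$ includes the effect on $\xi$ of the motion at all later sites. This effect need not be small, but it is bounded.

\begin{lemma}\label{second}
We have $|\delta(\xi)|_2=O(1)$.
\end{lemma}

\begin{proof}
Differentiating the expansion of $v$, we can write $\delta(v)$ as a sum of terms
\[
 c\,y'\sigma^j(\Xi)y'',\qquad c\in\C,\quad0\leq j<d,
\]
where $y',y''$ are contractions in $M_{[0,d)}$ and the sum of the $|c|$ is $O(1)$. The same is true of $\delta(g)$, and of $\delta(w_n)$ with $I_n$ in place of $[0,d)$. In particular these elements have $2$-norm $O(m^{-1/2})$, uniformly in $n$. Since $X_k=Y_k^*W$, it now suffices to show that $|\delta(Y_k)|_2=O(1)$ uniformly in $k\leq m+1$.

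Expand $\delta(Y_k)$ by the Leibniz rule. The term in which $w_n$ is differentiated lies in the closed span of the spaces $Ms^{(j)}M$, $j\in I_n$. By \eqref{orth} these terms are orthogonal, so their sum has $2$-norm $O(1)$. The remaining terms add up to
\[
 \Bigl(\sum_{1\leq i<k}Y_i\,\delta(v)v^*\,Y_i^*\Bigr)Y_k.
\]
Substitute the expansion of $\delta(v)$ and the formula for $\Xi$. We see that it is enough to prove
\begin{equation}\label{double}
 \Bigl|\sum_{i<k}\sum_{l=1}^mT_{il}\Bigr|_2\leq3m,\qquad T_{il}=Y_i\,y'V_l\,s^{(j)}\,V_l'y''\,Y_i^*.
\end{equation}
Here $0\leq j<d$, the elements $y',y''\in M_{[0,d)}$ are contractions, and $(V_l,V_l')$ is either $(\sigma^j(X_l),\sigma^j(Y_l))$ for all $l$, or $(\sigma^j(Y_l^*),\sigma^j(X_l^*))$ for all $l$.

In both cases $V_l$ commutes with $B$ and $V_lV_{l'}^*=\sigma^j(Y_l^*Y_{l'})$. Hence
\[
 E\bigl((Y_{i'}y'V_{l'})^*\,Y_iy'V_l\bigr)=E\bigl(y'^*\,Y_{i'}^*Y_i\,y'\,\sigma^j(Y_l^*Y_{l'})\bigr).
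\]
Suppose that $n$ belongs to exactly one of the intervals $\mc I(i,i')$ and $\mc I(l,l')$. Then exactly one factor on the right involves the sites in $I_n+[0,d)$, namely $w_n^{\pm1}$ or $\sigma^j(w_n)^{\pm1}$. That factor is centered, so the expectation vanishes by \eqref{single}. By \eqref{orth}, $T_{il}\perp T_{i'l'}$ unless the two intervals coincide.

The intervals coincide only if $(i',l')=(i,l)$ or $\{i,i'\}=\{l,l'\}$. So for $i\neq l$, the vector $T_{il}$ is orthogonal to every $T_{i'l'}$ other than $T_{il}$ and $T_{li}$. Since $|T_{il}|_2\leq1$, the terms with $i\neq l$ contribute at most $\sqrt2\,m$ to the norm in \eqref{double}. Those with $i=l$ contribute at most $m$.
\end{proof}

\begin{lemma}\label{weak}
As $m\to\infty$, we have $\xi\to0$ and $\delta(\xi)\to-zs$ weakly in $L^2(\wM)$.
\end{lemma}

\begin{proof}
Both sequences are bounded, so it suffices to test them against a fixed product $y$ of elements of the $A^{(i)}$ and of semicircular generators. Take $m$ so large that $y$ involves only sites in $[0,m-d)$. Then $\tau(W^{\pm1}y)=0$ by \eqref{single}, and the first assertion follows from Lemma \ref{first}.

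By skew-symmetry and Lemma \ref{first},
\begin{align*}
 \tau(\delta(\xi)y)=-\tau(\xi\delta(y))
 &=-\sum_j\sum_{y=y's^{(j)}y''}\tau\bigl(\xi y'\sigma^j(\xi)y''\bigr)+O(m^{-1/2})\\
 &=-\frac12\sum_j\sum_{y=y's^{(j)}y''}\ \sum_{\alpha,\beta=\pm1}\tau\bigl(W^\alpha y'\sigma^j(W)^\beta y''\bigr)+O(m^{-1/2}).
\end{align*}
Suppose that $0<j<m-d$. The factor $\sigma^j(w_1)^\beta$ is supported on sites which exceed $m$ and are not divisible by $m$. Its support is disjoint from those of all the other factors, so the trace vanishes by \eqref{single}.

Suppose that $j=0$. Consider the free family consisting of $W^*(\wA^{(i)}:i<m)$ and $M_{I_1},\dotsc,M_{I_{m+1}}$. For this family $W$ is a reduced word which begins in $M_{I_1}$ and ends in $M_{I_{m+1}}$. Splitting $y'$ and $y''$ into their expectations and centered parts, we find that
\[
 \tau(W^\alpha y'W^\beta y'')=\begin{cases}\tau\bigl(zE(y')E(y'')\bigr),&\alpha=-\beta,\\0,&\alpha=\beta.\end{cases}
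\]
Therefore $\tau(\delta(\xi)y)\to-\sum_{y=y'sy''}\tau(zE(y')E(y''))$. By \eqref{sd}, applied to $zy$, this limit is $-\tau(zsy)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorb}]
By Lemma \ref{unitary} and a maximality argument, there is a countable partition of unity $(z_n)$ in $Z(B)$ by projections for which the conclusion of that lemma holds. We apply Proposition \ref{limit} to the family $(z_ns_p)_{n,p}$.

Fix $h=z_ns_p$, and take the flows of \ref{construction} with $z=z_n$. Since $\xi=z_n\xi$, they fix the other members of the family. So it is enough to check the hypotheses of Proposition \ref{zeno}. For $a\in A$ we have
\[
 |\theta_{m,t}(a^{(i)})-a^{(i)}|_2\leq2|t|\,\|a\|\,|\Xi|_2\to0,
\]
which gives (1). Hypothesis (2) holds with $\mc D=\mc P$ by Lemma \ref{first}. Hypothesis (3) holds because $h$ is analytic and $\delta(h)=\xi\in M$. Hypothesis (4) is Lemma \ref{weak}.
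\end{proof}

We can now finish the proof of Theorem \ref{mainthm}.

\begin{proof}[Proof of \textup{(iii)} $\Rightarrow$ \textup{(i)}]
Identify $B_1$ and $B_2$ by means of the isomorphism in (iii), and call this algebra $B$. Taking the free product with $\Lambda$ gives an isomorphism $\wA_1\to\wA_2$ over $B$. Applying it at every site gives a causal isomorphism $\wM_1\to\wM_2$. By Theorem \ref{absorb}, $M_k$ is causally isomorphic to $\wM_k$ for $k=1,2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondthm}\textup{(1)}]
By results of Dykema \cite{dyk1,dyk2}, $A*L(\F_\infty)\cong L(\F_\infty)$ for every hyperfinite $A$. So the system $(\wM,\sigma)$ is the same for all such $A$, including the algebra generated by a semicircular element. Now apply Theorem \ref{absorb}.
\end{proof}

\section{Tail algebras of finite index}\label{finite}

In this section $B$ is a $\mathrm{II}_1$ factor. The category $\mc C(B\subset A)$ consists of the finite direct sums of sub-bimodules of the powers $L^2(A)^{\otimes_Bk}$. Our aim is to show that it determines $B\subset\wA$. The computation is in the spirit of Popa and Shlyakhtenko \cite{ps}.

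\begin{para}\label{tools}\textbf{Three standard facts.}

(1) Let $B\subset Q$ be an inclusion of $\mathrm{II}_1$ factors of finite index. By \cite{pp} there are $a_1,\dotsc,a_n\in Q$ with $x=\sum_ja_jE(a_j^*x)$ for all $x\in Q$, and $\sum_ja_ja_j^*=[Q:B]$. The vector $\sum_ja_j\otimes a_j^*\in L^2(Q)\otimes_BL^2(Q)$ is $Q$-central. For any left $Q$-module $Y$, the map $\eta\mapsto\sum_ja_j\otimes a_j^*\eta$ is a nonzero multiple of a $Q$-linear isometry $Y\to L^2(Q)\otimes_BY$. Its adjoint is the multiplication map, which is therefore bounded.

(2) Let $R\subset D$, and let $u$ be a unitary in a larger algebra which commutes with $R$. Then $W^*(D,u)$ is canonically $D*_R(R\vot L(\Z))$ if and only if
\[
 \tau(d_0u^{\varepsilon_1}d_1\dotsb u^{\varepsilon_n}d_n)=0
\]
whenever $n\geq1$, $\varepsilon_j=\pm1$, $d_j\in D$, and $E_R(d_j)=0$ for those $0<j<n$ with $\varepsilon_j\neq\varepsilon_{j+1}$. Indeed such words have trace $0$ in the free product, and together with $D$ they span the $*$-algebra generated by $D$ and $u$. Compare \cite{ued}.

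(3) A \textit{symmetric} $D$-bimodule is a bimodule $H$ with an antiunitary involution $J$ such that $J(x\eta y)=y^*J(\eta)x^*$. Shlyakhtenko's construction \cite{shl1} (see also \cite[Section 3]{kv}) associates to it a tracial algebra $\Gamma(H)\supset D$, which depends only on the isomorphism class of $(H,J)$. Direct sums go to free products over $D$. For $R\subset D$, let $H_R=L^2(D)\otimes_RL^2(D)$ with $J(x\otimes y)=y^*\otimes x^*$. Then $\Gamma(H_R)\cong D*_R(R\vot L(\Z))$ over $D$.
\end{para}

We call a bimodule \textit{factorial} if its endomorphism algebra is a factor. In a factorial bimodule of finite right dimension over a $\mathrm{II}_1$ factor, sub-bimodules of equal right dimension are isomorphic.

\begin{lemma}\label{embed}
Let $B\subset Q$ be an inclusion of $\mathrm{II}_1$ factors of finite index, and let $N=N_0*_B\Lambda$ for some $N_0\supset B$. Suppose that every irreducible $B$-sub-bimodule of $L^2(Q)$ occurs in $L^2(N)$. Then there is an embedding $Q\to N$ over $B$, and any two are conjugate by a unitary in $B'\cap N$.
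\end{lemma}

\begin{proof}
Let $L=1\otimes L(\F_\infty)\subset\Lambda$. As an $L$-bimodule, $L^2(N)\ominus L^2(\Lambda)$ is a multiple of the coarse bimodule. So $L'\cap N=B$, and $N$ is a $\mathrm{II}_1$ factor.

Let $R$ be $B$ or $Q$, and let $K$ be an irreducible $R$-$B$-bimodule of finite right dimension. Write $K=q(\C^n\otimes L^2(B))$, with left action $\psi:R\to qM_n(B)q$. The endomorphism algebra of the $R$-$N$-bimodule $K\otimes_BL^2(N)$ is $\psi(R)'\cap qM_n(N)q$, and it contains $qL$. Its center thus lies in $\psi(R)'\cap qM_n(B)q=\C q$. So $K\otimes_BL^2(N)$ is factorial.

Put $X=L^2(Q)\otimes_BL^2(N)$. Take $R=B$ and $K\subset L^2(Q)$ irreducible. Since $K$ occurs in $L^2(N)$, there is a nonzero row $\zeta=\zeta q$ over $L^2(N)$ with $b\zeta=\zeta\psi(b)$. Its polar part gives a nonzero $B$-$N$-bimodule map $K\otimes_BL^2(N)\to L^2(N)$. It follows that $X\oplus L^2(N)$ is factorial as a $B$-$N$-bimodule.

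Next let $f$ be a minimal projection of $B'\cap Q$. Then $L^2(Q)f$ is an irreducible $Q$-$B$-bimodule, so $X_f=L^2(Q)f\otimes_BL^2(N)$ is a factorial $Q$-$N$-bimodule. Let $Y$ be any nonzero $Q$-$N$-sub-bimodule of $X$. Since $Q$ is a factor, $fY\neq0$. By the previous paragraph there is a nonzero $B$-$N$-bimodule map $T:L^2(N)\to fY$. Then $x\otimes\eta\mapsto xT\eta$ is a nonzero $Q$-$N$-bimodule map $X_f\to Y$, bounded by \ref{tools}(1). So no nonzero sub-bimodule of $X$ is disjoint from $X_f$, and $X$ is factorial as a $Q$-$N$-bimodule. Its endomorphism factor contains a copy of $L$, so is of type $\mathrm{II}_1$.

The right dimension of $X$ is $[Q:B]\geq1$. Hence $X$ has a $Q$-$N$-sub-bimodule of right dimension $1$. As a $B$-$N$-bimodule this is isomorphic to $L^2(N)$, and transporting the action of $Q$ gives an embedding $Q\to N$ over $B$.

Conversely, any such embedding makes $L^2(N)$ into a $Q$-$N$-bimodule of right dimension $1$, which is contained in $X$ by \ref{tools}(1). Any two of these bimodules are therefore isomorphic. The isomorphism is left multiplication by a unitary of $N$, which conjugates one embedding to the other and so commutes with $B$.
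\end{proof}

\begin{proposition}\label{static}
Let $B\subset A$ and $B\subset Q$ be inclusions of $\mathrm{II}_1$ factors of finite index, with $L^2(Q)\in\mc C(B\subset A)$. Then $A*_B\Lambda\cong A*_BQ*_B\Lambda$ over $B$.
\end{proposition}

\begin{proof}
Put $D=A*_B\Lambda$ and $D_1=D*_BQ$. Since $L^2(\Lambda)\ominus L^2(B)$ is a multiple of the trivial bimodule, $L^2(D)$ contains every tensor power of $L^2(A)\ominus L^2(B)$. By Lemma \ref{embed}, applied to $D$ and then to $D_1$, there are an embedding $\iota:Q\to D$ over $B$ and a unitary $w\in B'\cap D_1$ with $wxw^*=\iota(x)$ for $x\in Q$. Put $R=\iota(Q)$, and let
\[
 D_2=D_1*_R(R\vot L(\Z)).
\]
Let $t$ be the generator of $L(\Z)$ and put $u=tw$. Then $u$ commutes with $B$, and $u^*\iota(x)u=x$ for $x\in Q$. So $D$ and $u$ generate $D_2$. We claim that
\begin{equation}\label{hnn}
 D_2\cong D*_B(B\vot L(\Z))\qquad\text{over }D.
\end{equation}

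By \ref{tools}(2) for $t$, a word in $u^{\pm1}$ with coefficients in $D_1$, containing at least one $u^{\pm1}$, has trace $0$ under two conditions. Every coefficient $y$ in a subword $u^*yu$ should satisfy $E_R(y)=0$, and every coefficient $y$ in a subword $uyu^*$ should satisfy $E_Q(y)=0$.

Now take a word $d_0u^{\varepsilon_1}\dotsb u^{\varepsilon_n}d_n$ as in \ref{tools}(2) for $B\subset D$. Note that $E_Q(d)=0$ for centered $d\in D$. In each subword $u^*d_ju$, split $d_j$ into $E_R(d_j)$ and $d_j-E_R(d_j)$. Where the first summand is chosen, the subword collapses to a centered element of $Q$. The new coefficients which arise have the form
\[
 y=d\,x_1\,d'\,x_2\dotsb x_k\,d'',\qquad k\geq1,
\]
with $x_1,\dotsc,x_k\in Q$ centered. The interior elements of $D$ stood between $u$ and $u^*$, so they are centered. Hence $E_D(y)=0$, and in particular $E_R(y)=0$ and $\tau(y)=0$. If $y$ now stands in a subword $uyu^*$, then $d$ and $d''$ also stood between $u$ and $u^*$. They are then centered, and $E_Q(y)=0$. So every resulting term has trace $0$, whether or not some $u^{\pm1}$ remains. This proves \eqref{hnn}.

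Next we compare the symmetric $D_1$-bimodules $H_R$ and $H_B$. Take a basis $(a_j)$ for $B\subset R$ as in \ref{tools}(1), and put $\eta=[R:B]^{-1/2}\sum_ja_j\otimes a_j^*\in H_B$. Then $J\eta=\eta$. For $x,y\in D_1$,
\[
 \langle x\eta y,\eta\rangle=[R:B]^{-1}\sum_{j,k}\tau\bigl(E(a_k^*xa_j)E(a_j^*ya_k)\bigr)=\tau\bigl(E_R(x)E_R(y)\bigr).
\]
So $H_R$ is a direct summand of $H_B$ as a symmetric bimodule, and hence $H_R\oplus H_B^{\oplus\infty}\cong H_B^{\oplus\infty}$. Using \eqref{hnn}, \ref{tools}(3) and $\Lambda*_B\Lambda\cong\Lambda$, we obtain isomorphisms over $B$
\[
 D\cong D_2*_B\Lambda\cong\Gamma(H_R\oplus H_B^{\oplus\infty})\cong\Gamma(H_B^{\oplus\infty})\cong D_1*_B\Lambda\cong A*_BQ*_B\Lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondthm}\textup{(2)}]
Let $B\subsetneq A$ have finite index, with basis $(a_j)$. The element $\sum_ja_j^{(0)}a_j^{(1)*}$ commutes with $B$. The $a_j$ do not all lie in $B$, so by the computation \eqref{nonzero} its component of type $(0,1)$ is nonzero. Thus (R) holds.

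As a $B$-bimodule, $L^2(M)$ is a direct sum of tensor powers of $L^2(A)\ominus L^2(B)$, and every power occurs. So the irreducible objects of $\mc C(B\subset A)$ are exactly the irreducible sub-bimodules of $L^2(M)$. A causal isomorphism preserves the tail algebra, and therefore preserves this category.

Conversely, suppose that $B_1=B_2=B$ and that the two categories agree. By Proposition \ref{static},
\[
 \wA_1\cong A_1*_BA_2*_B\Lambda\cong\wA_2\qquad\text{over }B.
\]
So $\wM_1$ and $\wM_2$ are causally isomorphic, and the result follows from Theorem \ref{absorb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondthm}\textup{(3)}]
Finite depth means that $\mc C(B\subset A)$ is a fusion category. It is nontrivial unless $L^2(A)$ is a multiple of the trivial bimodule, that is, unless $A=B\otimes M_n(\C)$. We understand the statement to exclude these matrix amplifications, which by (2) form a single further class, corresponding to the trivial category.

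We use the categorical form of Popa's classification theorem \cite{pop1}, for which see \cite[Section 3]{hp}. It states that every unitary fusion category is equivalent to a full subcategory of the finite index bimodules over the hyperfinite $\mathrm{II}_1$ factor $\mc R$, and that any two such realizations are conjugate by an invertible bimodule. That is, one is isomorphic to an amplification of the other.

The amplification can be removed. Given a realization over $B\cong\mc R$, tensor it with the trivial bimodule over $\mc R$. The new realization is isomorphic to all its amplifications, because $\mc R^t\cong\mc R$. By uniqueness, the original realization is isomorphic to one of these, so it has the same property. Hence unitarily equivalent categories are carried onto each other by an isomorphism of the tail algebras. Together with (2), this shows that the abstract category is a complete invariant.

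Finally, given a realization of a nontrivial category over $B$, let $K$ be the sum of its irreducible objects and let $A=\End(K_B)$. Then $L^2(A)\cong K\otimes_B\overline K$ belongs to the category and contains $K$. So every nontrivial unitary fusion category occurs.
\end{proof}

\begin{remark}
If the matrix amplifications $B\subset B\otimes M_n(\C)$, $n\geq2$, are admitted in Theorem \ref{secondthm}(3), the proof gives a bijection between the causal isomorphism classes and all unitary fusion categories, the trivial one included.
\end{remark}

\end{document}
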